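\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{notation}[thm]{Notation}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Ch}{\hat{\mathbb{C}}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\J}{\mathcal{J}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\intr}{int}

\begin{document}

\title{Quadrature Domains and the Entire Mandelbrot Set}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every quadratic polynomial with connected Julia set can be conformally mated with the congruence subgroup generated by $-1/z$ and $z+2$. For every real parameter in $[-2,1/4]$ the mating is a Schwarz function. In any degree, we mate punctured sphere groups with all polynomials having connected Julia set and no indifferent cycle, including the infinitely renormalizable ones. The main tool is a power bound for the area of the set of points whose orbits pass close to a repelling cycle.
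\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A conformal mating of a polynomial with a Fuchsian group is a holomorphic map which behaves like the polynomial on one part of the sphere and like the group on the rest. This paper asks which polynomials can be mated with a given group with cusps.

Let $p_c(z):=z^2+c$, and let $\mathcal M$ be the Mandelbrot set. We write $K(p)$ and $\J(p)$ for the filled Julia set and the Julia set of a polynomial $p$. Let $\Gamma<\mathrm{PSL}(2,\mathbb Z)$ be generated by $z\mapsto -1/z$ and $z\mapsto z+2$. The ideal triangle in $\mathbb H$ with vertices $\infty,-1,1$ is a fundamental domain, and outside this triangle $\Gamma$ is encoded by the map
\begin{equation}\label{rho}
\rho(z):=\begin{cases} z+2 & \text{if } \operatorname{Re}z\le -1,\\ -1/z & \text{if } |z|\le 1,\\ z-2 & \text{if } \operatorname{Re}z\ge 1.\end{cases}
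\end{equation}
The mating $p_c\sqcup\Gamma$ is obtained by replacing the dynamics of $p_c$ in the basin of infinity by $\rho$. The precise definition is given in Section \ref{sec_def}. It is the usual one when $\J(p_c)$ is locally connected, and in all cases it requires a homeomorphic conjugacy on the whole of $K(p_c)$.

Lazebnik \cite{La} constructed $p_c\sqcup\Gamma$ for $c\in(-3/4,1/4)$ and identified it as the Schwarz function of a quadrature domain. Here an open set $\Omega$ is a \emph{quadrature domain}, with \emph{Schwarz function} $\sigma$, if $\sigma$ is continuous on $\overline\Omega$, meromorphic in $\Omega$, and equal to $\bar z$ on $\partial\Omega$. Our main result removes every restriction on $c\in\mathcal M$.

\begin{thmx}\label{thmA}
For every $c\in\mathcal M$ there exists a conformal mating $p_c\sqcup\Gamma$. If $c$ is real, it can be taken to be the Schwarz function of
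\begin{enumerate}
\item a Jordan domain, if $c\in(-3/4,1/4]$;
\item the disjoint union of a round disc and a M\"obius image of a cardioid, touching at one point, if $c\in[-2,-3/4]$.
\end{enumerate}
\end{thmx}

The group $\Gamma$ belongs to a family $\mathcal T_d$, $d\ge2$, of marked groups uniformizing punctured spheres with at most one cone point, of order two (Definition \ref{groups}). These are the quasiconformal deformations of the groups $\Gamma_d$ of \cite{La}. Matings with these groups, and with the related reflection groups, were constructed in \cite{LLMM,LMMN,MM1,MM2}. The strongest previous result that we know of is due to Luo, Lyubich and Mukherjee.

\begin{thm}[\cite{LLM}]\label{LLM}
Let $p$ be a polynomial of degree $d$ with connected Julia set, and let $\Lambda\in\mathcal T_d$. Suppose that $p$ is geometrically finite, or that $p$ is at most finitely renormalizable and has only repelling cycles in $\C$. Then a conformal mating $p\sqcup\Lambda$ exists and is unique up to M\"obius conjugacy.
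\end{thm}

Theorem \ref{LLM} does not cover Siegel or Cremer parameters. For infinitely renormalizable parameters, such as the Feigenbaum parameter, \cite{LLM} gives a \emph{combinatorial} mating, which has the correct rational lamination but is not shown to be conjugate to $p$. More recently, Luo, Mj and Mukherjee \cite{LMM} mated most cocompact lattices with all polynomials of a suitable degree with connected Julia set. For lattices with cusps they treat hyperbolic polynomials, and they point out that analytic limitations prevent the general case. Matings with the modular group as correspondences go back to \cite{BP} and have been studied through parabolic rational maps \cite{BL,PR}. In that setting there is one parabolic fixed point, whereas \eqref{rho} also has a parabolic $2$-cycle.

Our method is independent of the degree and makes no assumption on renormalization. If $p$ is monic of degree $d$ and $\J(p)$ is connected, we call the landing points of the external rays of angles $j/(d+1)$ the \emph{marked points} of $p$. They have period $1$ or $2$, and they are the points which get glued to the vertices of the fundamental polygon.

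\begin{thmx}\label{thmB}
Let $p$ be a monic polynomial of degree $d\ge2$ with connected Julia set and repelling marked points. Suppose that either $p$ has no irrationally indifferent cycle, or no marked point lies in the $\omega$-limit set of a recurrent critical point. Then a conformal mating $p\sqcup\Lambda$ exists for every $\Lambda\in\mathcal T_d$. The conjugacy on $K(p)$ is the restriction of a David homeomorphism $\psi$ of $\Ch$ with $\bar\partial\psi=0$ almost everywhere on $K(p)$.
\end{thmx}

In particular, Theorem \ref{thmB} applies to every polynomial with connected Julia set and no indifferent cycle.

The mating turns repelling points into parabolic ones, so it cannot be built by quasiconformal surgery. The idea of using David's theorem instead is due to Ha\"issinsky \cite{H1}. It was developed for matings in \cite{LMMN}, where the necessary area estimate comes from the John property of the Fatou components. That property is not available here, and we replace it by the following dynamical estimate.

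\begin{thmx}\label{thmC}
Let $p$ be a polynomial with connected Julia set, and let $a$ be a repelling periodic point. Suppose that
\begin{enumerate}
\item[(i)] $p$ has no irrationally indifferent cycle, or
\item[(ii)] $a$ does not lie in the $\omega$-limit set of a recurrent critical point.
\end{enumerate}
Then there are $C,\varepsilon>0$ such that for all small $r>0$,
\[ \operatorname{area}\{z : |p^n(z)-a|<r \text{ for some } n\ge0\}\le Cr^{\varepsilon}. \]
\end{thmx}

Case (ii) is essentially the situation of \cite{H1}. The main point is case (i), where recurrent critical orbits may accumulate on $a$. There we use a theorem of Kiwi \cite{Ki} to find neighborhoods of $a$ whose first entry maps have bounded degree, as for puzzle pieces (compare \cite{KvS}). We deduce that near any point whose orbit comes $r$-close to $a$, a definite proportion of points make one of their \emph{last} visits to $a$ at distance about $r$. An orbit has boundedly many last visits, and summing over scales gives the estimate. Pullbacks of bounded degree are used in a related way to prove porosity in \cite{PRo}.

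Theorems \ref{thmB} and \ref{thmC} rely only on published results. Theorem \ref{thmA} also quotes two preprints: Theorem \ref{LLM} for the two parameters $1/4$ and $-3/4$, and the Mother Hedgehog theorem of Dudko and Lyubich \cite{DL} for parameters with an irrationally indifferent cycle, none of which is real.

The paper is organized as follows. Section \ref{sec_group} compares $\rho$ with $z^d$, and Section \ref{sec_def} defines conformal mating. Section \ref{sec_top} constructs the neighborhoods used in Section \ref{sec_area} to prove Theorem \ref{thmC}. Theorems \ref{thmB} and \ref{thmA} are proved in Sections \ref{sec_david} and \ref{sec_quad}. Section \ref{sec_rem} discusses variants and remaining questions.

\section{Group Structure}\label{sec_group}

\begin{notation}
Fix $d\ge2$ and let $m(z):=z^d$. Indices $j$ are taken modulo $d+1$. We put $j^*:=-j-1$ and $e_j:=e^{2\pi ij/(d+1)}$, so that $m(e_j)=e_{-j}$.
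\end{notation}

\begin{definition}\label{groups}
Let $\Pi$ be an ideal polygon, closed in $\D$, with vertices $v_0,\dots,v_d$ in counterclockwise order. Let $s_j$ be the side joining $v_j$ to $v_{j+1}$, and let $\D_j$ be the closed half-plane beyond $s_j$. Suppose that $\gamma_j\in\operatorname{Aut}(\D)$ satisfy
\[ \gamma_j(v_j)=v_{-j},\qquad \gamma_j(v_{j+1})=v_{-j-1},\qquad \gamma_{j^*}=\gamma_j^{-1}, \]
and that each $\gamma_{j-1}^{-1}\gamma_j$ is parabolic. By Poincar\'e's theorem the $\gamma_j$ generate a Fuchsian group $\Lambda$ with fundamental polygon $\Pi$. We denote the collection of these marked groups by $\mathcal T_d$. The \emph{Bowen--Series map} $\rho:\overline\D\setminus\intr\Pi\to\overline\D$ is defined by $\rho:=\gamma_j$ on $\overline{\D_j}$.
\end{definition}

\begin{rem}\label{regular}
Sending $(\infty,-1,1)$ to $(e_0,e_1,e_2)$ by a M\"obius map, we regard $\Gamma$ as an element of $\mathcal T_2$. Then \eqref{rho} becomes its Bowen--Series map. This map commutes with complex conjugation, and $\rho(z)=\bar z$ on $\partial\Pi$.
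\end{rem}

\begin{notation}
Write points of $\D\setminus\{0\}$ as $e^{2\pi i(x+iy)}$ with $x\in\mathbb R/\mathbb Z$ and $y>0$, so that $m$ is multiplication by $d$. The origin corresponds to $y=\infty$. With $\kappa:=1/(4d+4)$, set
\[ S_j:=\Big\{0<y\le1,\ \big|x-\tfrac{j}{d+1}\big|\le\kappa y\Big\},\qquad S:=\bigcup_jS_j,\qquad A:=\{0<y<1/d\}\setminus S. \]
\end{notation}

The conjugacy between $m$ and $\rho$ on $\T$ is known to have a David extension to $\D$ \cite{LMMN,MM1}. We need an extension whose distortion has a dynamical description, and we build one in the spirit of the sector model of \cite{H1}.

\begin{prop}\label{H}
Let $\Lambda\in\mathcal T_d$. There are an orientation-preserving homeomorphism $H$ of $\overline\D$, locally quasiconformal in $\D$, and a constant $C$ with the following properties.
\begin{enumerate}
\item $H(e_j)=v_j$, the set $H(S_j)$ is a horodisc at $v_j$, and $\rho(H(S_j)\setminus\intr\Pi)\subset H(S_{-j})$.
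\item $H(A)\cap\Pi=\emptyset$, and $\rho\circ H=H\circ m$ on $A\cup\T$.
\item For $k\ge0$ and almost every $z$, if the dilatation of $H$ at $z$ exceeds $C(k+1)$, then the $m$-orbit of $z$ meets $S\cap\{y\le d^{-k}\}$.
\end{enumerate}
For $\Lambda=\Gamma$, the map $H$ can be chosen to commute with complex conjugation.
\end{prop}

\begin{proof}
\emph{Two decompositions of $\D$.} Choose a $\Lambda$-invariant family of disjoint closed horodiscs based at the orbits of the vertices. Take them so small that each one meeting $\Pi$ is based at a vertex and meets only the two adjacent sides. Removing their interiors from the polygons $\gamma(\Pi)$, $\gamma\in\Lambda$, leaves compact right-angled $2(d+1)$-gons, which we call \emph{tiles}. The \emph{generation} of a tile is the number of geodesic sides crossed in reaching it from $\Pi$. The generation of a horodisc is the least generation of a tile touching it.

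A tile of generation $n\ge1$ is bounded by an \emph{inner} geodesic edge, two horocyclic \emph{lateral} edges, and an \emph{outer arc}. The outer arc consists alternately of $d$ inner edges of tiles of generation $n+1$ and $d-1$ edges on horodiscs of generation $n$.

For the second decomposition, let $\Theta_n:=\{t\in\mathbb R/\mathbb Z:(d+1)d^nt=0\}$ and $\Theta_{-1}:=\emptyset$. To each $t\in\Theta_n\setminus\Theta_{n-1}$ attach the \emph{triangle} $\{0<y\le d^{-n},\ |x-t|\le\kappa y\}$ of generation $n$. The triangles are disjoint, and those of generation $0$ are the $S_j$. The \emph{model tile} of generation $0$ is the disc $\{y\ge1\}$. The model tiles of generation $n\ge1$ are the closed trapezoids into which the triangles of generation less than $n$ cut the annulus $\{d^{-n}\le y\le d^{1-n}\}$. Their boundaries have the structure described above, with triangles in place of horodiscs.

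A piece of positive generation has \emph{address} $j$ if it lies in $\D_j$ or, in the model, over the arc from $e_j$ to $e_{j+1}$. On pieces of address $j$, the maps $\gamma_j$ and $m$ act in the same way. They carry the tiles of generation $n\ge2$ bijectively to the tiles of generation $n-1$ with address different from $j^*$. They carry the horodiscs, respectively the triangles, bijectively to those based outside the closed $j^*$-th arc, lowering the generation by one. Both preserve incidences.

\emph{Definition on tiles.} Map the model tile of generation $0$ onto the tile of generation $0$ by an orientation-preserving bi-Lipschitz map which sends the top of $S_j$ to the horocyclic edge at $v_j$. On the outer arc of the model tile of generation $1$ and address $j$, put
\begin{equation}\label{lift}
H:=\gamma_j^{-1}\circ H\circ m.
\end{equation}
Map the lateral edges of this tile to the corresponding lateral edges, with constant speed with respect to $u:=\log_d(1/y)$ and horocyclic length. Now $H$ is bi-Lipschitz on the boundary of the tile. Both tiles are bi-Lipschitz images of a closed disc, so $H$ has a bi-Lipschitz extension to the interior.

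On tiles of generation $n\ge2$ and address $j$, define $H$ inductively by \eqref{lift}. The definitions agree on common edges, because \eqref{lift} holds on all outer arcs. The dilatation of $H$ is bounded on the union of the tiles.

\emph{Definition on triangles.} The coordinates $u$ and $\tau:=(x-\frac j{d+1})/(\kappa y)$ identify $S_j$ quasiconformally with $[0,\infty)\times[-1,1]$. Let $\Xi$ map this half-strip onto the closed right half-plane, by
\[ \Xi(u,\tau):=(1+u)e^{i\pi\tau/2}\quad\text{for } u\ge1, \]
and by a bi-Lipschitz map onto the remaining half-disc for $u\le1$. The dilatation of $\Xi$ is $O(1+u)$.

Identify the horodisc at $v_j$ with the closed right half-plane by a M\"obius map sending $v_j$ to $\infty$. The map $H$ already sends $\partial S_j\cap\D$ onto the horocycle. By \eqref{lift}, its speed with respect to $u$ on the lateral edges takes only finitely many values. Hence on the imaginary axis $H\circ\Xi^{-1}(it)=ih(t)$, where $h$ is an increasing bi-Lipschitz homeomorphism of $\mathbb R$. Define $H$ on $S_j$ by $H\circ\Xi^{-1}(s+it):=s+ih(t)$. Its dilatation there is $O(1+u)$.

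Extend $H$ to the other triangles by \eqref{lift}, which is consistent with the values on their boundaries. Both decompositions are locally finite, so $H$ is a locally quasiconformal homeomorphism of $\D$. Property (3) holds, as do the parts of (1) and (2) which concern the open disc.

\emph{Extension to $\T$.} Consider the region in $\{y<d^{-n}\}$ between the triangles at two consecutive points of $\Theta_n$. It is mapped into the half-plane beyond a side separating generations $n$ and $n+1$. By local finiteness of the tessellation, the Euclidean diameters of these half-planes tend to $0$ uniformly as $n\to\infty$. Also, $H(z)$ tends to the base point of a horodisc as $z$ tends to the tip of the corresponding triangle within it.

For each $n$, every point of $\T$ has a neighborhood in $\D$ covered by at most two such regions and the part of one triangle below height $d^{-n}$. Thus $H$ extends continuously to $\T$. On the dense set $\bigcup\Theta_n$ the extension is injective and preserves cyclic order, so it is a homeomorphism. Now (1) and (2) follow by continuity.

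For $\Gamma$, all choices can be made symmetrically. On a symmetric tile, and on the part $u\le 1$ of $S_0$, one chooses the map on one half and reflects.
\end{proof}

\section{Conformal Mating Definition}\label{sec_def}

\begin{notation}
Let $p$ be monic of degree $d$ with connected Julia set. Let $\phi_p:\D\to\Ch\setminus K(p)$ be the B\"ottcher map, with $\phi_p(z)\sim1/z$ at $0$ and $\phi_p\circ m=p\circ\phi_p$. The marked points are $a_j:=\lim_{r\to1}\phi_p(re_j)$. We put $\mathcal E:=H|_\T$. This is the only orientation-preserving conjugacy from $m|_\T$ to $\rho|_\T$ with $\mathcal E(1)=v_0$.
\end{notation}

\begin{definition}\label{mating}
A map $\sigma$ is a \emph{conformal mating} $p\sqcup\Lambda$ if there exist an orientation-preserving homeomorphism $\psi_p$ of $\Ch$, conformal on $\intr K(p)$, and a conformal isomorphism $\psi_\Lambda:\D\to\Ch\setminus\psi_p(K(p))$ such that, with $\Omega:=\Ch\setminus\overline{\psi_\Lambda(\Pi)}$:
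\begin{enumerate}
\item $\sigma:\overline\Omega\to\Ch$ is continuous, and meromorphic in $\Omega$;
\item $\sigma\circ\psi_p=\psi_p\circ p$ on $K(p)$, and $\sigma\circ\psi_\Lambda=\psi_\Lambda\circ\rho$ on $\D\setminus\intr\Pi$;
\item $\psi_\Lambda^{-1}\circ\psi_p\circ\phi_p$ extends continuously to $\T$ with boundary values $\mathcal E$.
\end{enumerate}
\end{definition}

\begin{rem}
Suppose that $\J(p)$ is locally connected. Then (3) shows that $\psi_\Lambda$ extends continuously to $\T$, and that $\psi_\Lambda(\mathcal E(t))=\psi_p(w)$ exactly when $w=\phi_p(t)$. This is the gluing required in \cite{La,LLM}. Conversely, given a mating in that sense, extending $\psi_p$ off $K(p)$ by $\psi_\Lambda\circ H\circ\phi_p^{-1}$ gives the data of Definition \ref{mating}.
\end{rem}

\section{Topology of the Julia Set}\label{sec_top}

\begin{notation}
In this section and the next, $p$ is a polynomial with connected Julia set $\J$. Periodic points count as preperiodic. We write $D(y,r)$ for a Euclidean disc and $|E|$ for the area of $E$. Standard facts on local dynamics and external rays can be found in \cite{Mi}.
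\end{notation}

\begin{definition}\label{padded}
A set $G\subset\C$ is \emph{tame} if, for some $j_0$, the closure of $\bigcup_{j\ge j_0}p^j(G)$ meets $\J$ only in periodic points. A bounded set $Y\subset\C$ is \emph{padded} if for every $L\ge1$ there are a tame set $G\supset Y$ and $\delta>0$ such that every disc $D(y,r)$ with $r\le1$ and $\dist(y,Y)\le Lr$ contains a disc of radius $\delta r$ lying in $G$.
\end{definition}

\begin{rem}\label{nowhere}
Subsets, finite unions and preimages of tame sets are tame. Compact subsets of the Fatou set are tame, by Sullivan's theorem and the classification of periodic components.

We will also use the following consequence of compactness. Given a closed nowhere dense set, a bounded region and $r_0>0$, there is $\eta>0$ such that every disc of radius at least $r_0$ centered in the region contains a disc of radius $\eta$ at distance at least $\eta$ from the set. Applied to $\J$, this shows that only small $r$ need be considered in Definition \ref{padded}.
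\end{rem}

\begin{prop}\label{padded_basic}
Compact subsets of $\C\setminus\J$ are padded. So are subsets, finite unions and $p$-preimages of padded sets.
\end{prop}

\begin{proof}
Only the statement on preimages needs an argument. Let $Y$ be padded, and let $r\le 1$ and $\dist(y,p^{-1}(Y))\le Lr$. Choose $y'\in D(y,r/2)$ whose distance to every critical point is at least a fixed multiple of $r$. Factoring $p'$, we find $c\in(0,1/2)$ and $C>0$, depending only on $\deg p$ and $L$, such that
\[ |p'/p'(y')-1|\le\tfrac12 \text{ on } D(y',cr),\qquad |p'|\le C|p'(y')| \text{ on } D(y',(L+1)r). \]
So $p(D(y',cr))$ contains a disc about $p(y')$ of radius comparable to $r|p'(y')|$, and $\dist(p(y'),Y)=O(r|p'(y')|)$. This disc contains a disc of comparable radius in a tame set $G\supset Y$ independent of $y$ and $r$. Pulling back gives the required disc in $p^{-1}(G)$.
\end{proof}

\begin{prop}\label{paths}
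Let $a$ be a repelling or parabolic periodic point, and let $\ell$ be a bounded path in the Fatou set landing at $a$. Suppose that either
\begin{enumerate}
\item $\ell=\bigcup_{n\ge0}g^n(\ell_0)$, where $\ell_0$ is a compact path and $g$ is the local inverse, fixing $a$, of an iterate $P$ of $p$; or
\item $a$ is parabolic and $\ell$ is a short segment in an attracting direction.
\end{enumerate}
Then $\ell\cup\{a\}$ is padded.
\end{prop}

\begin{proof}
By Proposition \ref{padded_basic}, it suffices to treat small discs $D=D(y,r)$ close to $a$ with $\dist(y,\ell)\le Lr$. Passing to a subdisc of comparable radius and enlarging $L$, we may assume that $r/|y-a|$ is less than a small fixed constant.

Suppose that $a$ is repelling, and work in a linearizing disc with $a=0$. There $\J$ agrees with a closed nowhere dense set $J'\subset\C$ which is invariant under the multiplier. Let $G_\eta$ be the set of points of the disc with $\dist(z,J')\ge\eta|z|$. The $P$-orbit of a nonzero point of $G_\eta$ stays in $G_\eta$ until it reaches a fixed compact subset of the Fatou set, so $G_\eta$ is tame. The tail of $\ell$ lies in some $G_{\eta_0}$. If $r/|y|$ is below a threshold depending on $L$ and $\eta_0$, then $D\subset G_{\eta_0/2}$. Otherwise, rescale by a power of the multiplier so that $|y|$ is comparable to $1$, and apply Remark \ref{nowhere} to $J'$. This gives a disc of radius $\delta r$ in $D\cap G_\eta$, with $\delta$ and $\eta$ independent of $D$.

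Suppose that $a$ is parabolic with $q$ attracting directions. We may take $P(a)=a$ and $P'(a)=1$. Cover a punctured neighborhood of $a$ by small sectors of opening $3\pi/(2q)$ centered on the attracting and repelling directions. Then $D$ lies in one of them. The attracting sectors are tame, so assume that $D$ lies in a repelling sector.

A slightly larger sector carries a univalent Fatou coordinate $\zeta$, which has bounded distortion on $D$. In this coordinate $P$ is $\zeta\mapsto\zeta+1$, and $\J$ agrees with a closed, nowhere dense, $1$-periodic subset $J'$ of a horizontal strip. Let $G_\eta$ be the set of points of the repelling sector with $\dist(\zeta,J')\ge\eta$. Such a point moves horizontally until it reaches an attracting sector or a fixed compact subset of the Fatou set, so $G_\eta$ is tame.

If $\operatorname{diam}\zeta(D)$ is below a threshold depending on $L$ and $\ell$, then $D(y,2Lr)$ lies in the larger sector, meets $\ell$, and has small image under $\zeta$. We are then in case (1), and the tail of $\zeta(\ell)$ is a union of integer translates of a compact set disjoint from $J'$. So $D\subset G_\eta$ for a fixed $\eta$. Above the threshold, $\zeta(D)$ contains a disc of comparable size at a definite distance from $J'$. For bounded sizes this follows from periodicity and Remark \ref{nowhere}, and for large sizes it holds because $J'$ lies in a strip. Finally, $\ell\cup\{a\}$ is itself tame, since its tail lies in an attracting sector or in some $G_\eta$.
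\end{proof}

We need the following two results. The first is the statement that periodic points have trivial fibers in the sense of \cite{Ki}.

\begin{thm}\label{kiwi}
Suppose that $p$ has no irrationally indifferent cycle.
\begin{enumerate}
\item \emph{(Kiwi \cite{Ki})} If $a\in\J$ is periodic and $\xi\in\J\setminus\{a\}$, there is a finite set $Z\subset\J\setminus\{a,\xi\}$ of preperiodic points such that $a$ and $\xi$ lie in different components of $\J\setminus Z$.
\item \emph{(Roesch--Yin \cite{RY})} Every bounded Fatou component of $p$ is a Jordan domain.
\end{enumerate}
\end{thm}

\begin{prop}\label{cuts}
Suppose that $p$ has no irrationally indifferent cycle, and let $Z\subset\J$ be a nonempty finite set of preperiodic points. There is a continuum $\Sigma\subset\Ch$ with $\infty\in\Sigma$ and $\Sigma\cap\J=Z$, whose bounded subsets are padded, such that different components of $\J\setminus Z$ lie in different components of $\Ch\setminus\Sigma$.
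\end{prop}

\begin{proof}
Each point of $Z$ is the landing point of a finite, positive number of external rays, all preperiodic. Their bounded parts, together with their landing points, are padded by Propositions \ref{padded_basic} and \ref{paths}.

Next let $O$ be a bounded Fatou component and $b\in Z\cap\partial O$. We claim that some path in $O$ landing at $b$ has padded closure. By Theorem \ref{kiwi}(2), each map $p^n:\overline O\to\overline{p^n(O)}$ is equivalent to a finite Blaschke product on $\overline\D$, and so is a local homeomorphism at $b$. By lifting paths, we may therefore assume that $O$ and $b$ are fixed by an iterate $P$, with $P'(b)=1$ if $b$ is parabolic. For the same reason, the local inverse $g$ of $P$ at $b$ sends points of $O$ near $b$ into $O$.

If $O$ contains an attracting sector at $b$, use Proposition \ref{paths}(2). Otherwise, take $z\in O$ near $b$ and join it to $g(z)$ by a path $\ell_0\subset O$ near $b$. In the parabolic case $\ell_0$ avoids the attracting sectors, so it lies in a repelling petal. In either case $g^n(\ell_0)\to b$ within $O$, and Proposition \ref{paths}(1) proves the claim.

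Since $K(p)$ is full, two bounded Fatou components share at most one boundary point. So only finitely many of them have two points of $Z$ on their boundary. In each such component, join every such pair of points by a padded path. Let $\Sigma$ be the union of these paths, the rays landing in $Z$, and $Z\cup\{\infty\}$.

Let $\chi:\J\setminus Z\to\{0,1\}$ be locally constant. We show:
\begin{itemize}
\item[($*$)] If no ray with angle in a closed arc $I$ lands in $Z$, and the rays at the two ends of $I$ land, then $\chi$ has the same value at their landing points.
\end{itemize}
Extend $\chi$ to a smooth function on $\C\setminus Z$ which is locally constant near $\J\setminus Z$. Let $Q$ be the half-strip in the basin of infinity consisting of the points with angle in $I$ and potential at most $1$. Suppose that the two values differ. For generic $t\in(0,1)$, the level set $\{\chi=t\}$ is a $1$-manifold, closed in $\C\setminus Z$, which crosses the three sides of $Q$ transversally in an odd total number of points. Hence it contains a half-open arc in $Q$ tending to $\J$. The accumulation set of this arc is connected and lies in $Z$, so the arc lands at a point of $Z$. By Lindel\"of's theorem, a ray with angle in $I$ lands there too. This contradiction proves ($*$).

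Landing points are dense in $\J$, so ($*$) leaves only finitely many possibilities for $\chi$. Therefore the components of $\J\setminus Z$ are relatively open and closed. Let $\chi$ be the indicator function of one of them.

Suppose that a path in $\Ch\setminus\Sigma$ joins $\{\chi=0\}$ to $\{\chi=1\}$. Then it has a subpath which runs through a single Fatou component $O$ and has endpoints $z_0,z_1\in\partial O$ with $\chi(z_i)=i$. If $O$ is bounded, both arcs of $\partial O$ between $z_0$ and $z_1$ meet $Z$, so the subpath crosses a path of $\Sigma$. If $O$ is the basin of infinity, Lindel\"of's theorem gives rays landing at $z_0$ and $z_1$ whose angles are joined by an arc $I$ as in ($*$). Both cases are contradictory.
\end{proof}

\begin{prop}\label{nbhd}
Suppose that $p$ has no irrationally indifferent cycle. Then every periodic point $a\in\J$ has arbitrarily small simply connected neighborhoods with padded boundary.
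\end{prop}

\begin{proof}
Let $D$ be a small disc about $a$. For $\xi\in\J\cap\partial D$, Theorem \ref{kiwi}(1) and Proposition \ref{cuts} give a continuum $\Sigma_\xi$ separating $\xi$ from $a$. Let $V_\xi$ be the component of $\Ch\setminus\Sigma_\xi$ containing $\xi$. Finitely many sets $V_{\xi_i}$ cover $\J\cap\partial D$. Let $U$ be the component of $D\setminus\bigcup_i\Sigma_{\xi_i}$ containing $a$. It is simply connected, because $(\Ch\setminus D)\cup\bigcup_i\Sigma_{\xi_i}$ is connected. Its boundary lies in the union of the sets $\Sigma_{\xi_i}\cap\overline D$ and the compact subset $\partial D\setminus\bigcup_iV_{\xi_i}$ of the Fatou set, so it is padded.
\end{proof}

\section{Area Estimates}\label{sec_area}

\begin{prop}\label{density}
Let $f:W\to U$ be a proper holomorphic map of degree at most $\Delta$ between bounded simply connected domains, and let $x\in W$. Suppose that $B\subset U$ contains a hyperbolic disc of radius $1/R$ whose center is within hyperbolic distance $R$ of $f(x)$. Then for some $r>0$,
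\[ |f^{-1}(B)\cap D(x,r)|\ge c\,|D(x,r)|, \]
where $c>0$ depends only on $\Delta$ and $R$.
\end{prop}

\begin{proof}
Uniformize $(W,x)$ and $(U,f(x))$ by $(\D,0)$. Then $f$ is a Blaschke product fixing $0$, and the center $w$ of the given disc satisfies $|w|\le s(R)<1$. The moduli of the zeros of $(f-w)/(1-\bar wf)$ have product $|w|$. So one of these zeros has modulus at most $s(R)^{1/\Delta}$. By the Schwarz lemma, the hyperbolic disc of radius $1/R$ about this zero lies in $f^{-1}(B)$. Now apply the Koebe distortion theorem to the Riemann map of $W$.
\end{proof}

\begin{thm}[Ma\~n\'e \cite{Ma}]\label{mane}
Let $a\in\J$ be neither a parabolic periodic point nor in the $\omega$-limit set of a recurrent critical point. Then there is $\Delta$ such that, for every sufficiently small disc $U$ about $a$ and every $n$, the map $p^n$ has degree at most $\Delta$ on each component of $p^{-n}(U)$.
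\end{thm}

\begin{proof}[Proof of Theorem \ref{thmC}]
Choose a simply connected neighborhood $U$ of $a$, of diameter less than $1$ and compactly contained in a linearizing neighborhood. In case (i) take it from Proposition \ref{nbhd}, and in case (ii) from Theorem \ref{mane}. Let $P$ be an iterate of $p$ fixing $a$ whose local inverse $g$ satisfies $g(\overline U)\subset U$. Put
\[ U_k:=g^k(U),\qquad N_k:=P^{-1}(U_k)\setminus U_{k+1},\qquad E_k:=\bigcup_{n\ge0}P^{-n}(U_k). \]
The sets $E_k$ decrease, and $E_0$ is bounded. The set $U_{k+1}$ is a component of $P^{-1}(U_k)$, and $N_k\cap U_1=\emptyset$.

It suffices to show that $|E_k|$ decays exponentially. Indeed, $U_k$ contains a disc about $a$ whose radius is at least a constant times $|P'(a)|^{-k}$. Moreover, the hypothesis holds at every point of the cycle of $a$, and one iterate $P$ serves for all of them. If the $p$-orbit of a point comes $r$-close to $a$, then its $P$-orbit comes $O(r)$-close to this cycle.

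\emph{Step 1: choice of discs.} We find a tame set $G$, constants $R$ and $k_1$, and discs
\[ B_y\subset (G\cap U)\setminus U_{k_1}, \]
such that $B_y$ contains a hyperbolic disc of $U$ of radius $1/R$ centered within hyperbolic distance $R$ of $y$.

In case (i) we do this for all $y\in U$, and with $G\supset\partial U$. Put $r_y:=\dist(y,\partial U)$. Since $\partial U$ is padded, $D(y,r_y)$ contains a disc of radius $\delta r_y$ in $G$. If this disc meets $U_1$, then $r_y\ge\dist(U_1,\partial U)/2$. So for a large fixed $k_1$, it always contains a disc $B_y$ of radius $\delta r_y/4$ which avoids $U_{k_1}$. The hyperbolic bounds follow from the Schwarz lemma and Koebe's theorem.

In case (ii) we only need $y\in U_1$, and we let $G=B_y$ be one fixed closed disc in $U\setminus\J$.

The sets $\overline{N_k}$ decrease to $P^{-1}(a)\setminus\{a\}$, which consists of nonperiodic points of $\J$. As $G$ is tame, there are $j_0,k_0\ge1$ with
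\begin{equation}\label{avoid}
P^j(G)\cap N_{k_0}=\emptyset\qquad\text{for all } j\ge j_0.
\end{equation}

\emph{Step 2: bounded degree.} Let $k\ge k_0$ and $x\in E_{k+1}$. We claim that there are $n\ge0$ and a component $W\ni x$ of $P^{-n}(U_k)$ such that:
\begin{enumerate}
\item[(a)] $B_y$ is defined for $y:=P^{n+k}(x)$;
\item[(b)] $n=0$ or $P^{n-1}(W)\subset N_k$;
\item[(c)] the degree of $P^n:W\to U_k$ is bounded independently of $x$ and $k$.
\end{enumerate}
In case (ii), let $n$ be the first time at which the orbit of $x$ enters $U_{k+1}$. Then (a) and (b) are immediate, and (c) is Theorem \ref{mane}.

In case (i), let $n$ be the first time at which the orbit enters $U_k$. Again (a) and (b) are immediate. For $0\le t\le n$, let $W_t$ be the component of $P^{-t}(U_k)$ containing $P^{n-t}(x)$. These domains are simply connected, because $P$ is a polynomial.

Suppose that $W_s\cap W_t\neq\emptyset$ with $\tau:=t-s>0$. Applying $P^s$, we see that $W_\tau$ meets $U_k$. It also contains $P^{n-\tau}(x)\notin U_k$, so it contains a point $z\in\partial U_k$. For $i\le k$ the point $P^i(z)$ lies in $\partial U_{k-i}$, hence outside $U_k$. Since $P^\tau(z)\in U_k$, we get $\tau>k$. On the other hand,
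\[ P^k(z)\in\partial U\subset G\qquad\text{and}\qquad P^{\tau-1}(z)\in W_1\subset N_{k_0}, \]
so \eqref{avoid} gives $\tau-1-k<j_0$. Thus $k<\tau\le k+j_0$.

It follows that each critical point of $P$ lies in $W_t$ for at most $j_0+1$ values of $t$. So all but at most $(j_0+1)\deg P$ of the maps $P:W_t\to W_{t-1}$ are conformal. This proves (c).

\emph{Step 3: last visits.} Call $n\ge0$ an \emph{arrival time} of a point $z$ if $P^n(z)\in U_{k_0}$, and either $n=0$ or $P^{n-1}(z)\in N_{k_0}$. Its \emph{depth} is $\sup\{l:P^n(z)\in U_l\}$. Let $F_k$ be the set of points which have finitely many arrival times, one of the last $j_0+1$ of which has depth in $[k,k+k_1)$. These are Borel sets with $F_k\subset E_k$, and no point belongs to more than $(j_0+1)k_1$ of them. Therefore
\begin{equation}\label{overlap}
\sum_{k\ge l}|F_k|\le(j_0+1)k_1\,|E_l|\qquad\text{for } l\ge k_0.
\end{equation}

Let $k,x,n,W,y$ be as in Step 2, and let $f:=P^{n+k}:W\to U$. We claim that $f^{-1}(B_y)\subset F_k$. Let $z\in f^{-1}(B_y)$. Then $P^n(z)\in g^k(B_y)\subset U_k\setminus U_{k+k_1}$. By (b), $n$ is an arrival time of $z$, with depth in $[k,k+k_1)$. For $n\le i<n+k$ the point $P^i(z)$ lies in $U_1$, hence not in $N_{k_0}$. For $i\ge n+k+j_0$ it is not in $N_{k_0}$ either, by \eqref{avoid}. So at most $j_0$ arrival times follow $n$, which proves the claim.

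\emph{Step 4: summation.} By (c) and Proposition \ref{density}, every $x\in E_{k+1}$ is the center of a disc in which $F_k$ has density at least $c$, where $c>0$ is independent of $x$ and $k$. These discs have bounded radii, since $|F_k|<\infty$. The Vitali covering lemma gives $|E_{k+1}|\le25c^{-1}|F_k|$. Put $b_l:=\sum_{k>l}|E_k|$. By \eqref{overlap} these sums are finite, and there is $C$ such that
\[ b_l\le C|E_l|=C(b_{l-1}-b_l)\qquad\text{for } l\ge k_0. \]
Hence $b_l\le\frac{C}{C+1}\,b_{l-1}$, and $|E_{l+1}|\le b_l$ decays exponentially.
\end{proof}

\section{David Surgery}\label{sec_david}

\begin{thm}[David \cite{Da}; see also {\cite[Chapter 20]{AIM}}]\label{david}
Let $\mu$ be a measurable Beltrami coefficient on $\Ch$ with $|\mu|<1$. Suppose that the set $\{(1+|\mu|)/(1-|\mu|)>t\}$ has spherical area at most $Ce^{-\varepsilon t}$, for some $C,\varepsilon>0$ and all $t$. Then there is an orientation-preserving homeomorphism $\psi$ of $\Ch$, of class $W^{1,1}_{\mathrm{loc}}$, with $\bar\partial\psi=\mu\,\partial\psi$ almost everywhere. If $f$ is an orientation-preserving $W^{1,1}_{\mathrm{loc}}$ embedding of an open set which solves the same equation there, then $f\circ\psi^{-1}$ is conformal.
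\end{thm}

Such a map $\psi$ is called a \emph{David homeomorphism}.

\begin{proof}[Proof of Theorem \ref{thmB}]
Write $K:=K(p)$, $\phi:=\phi_p$ and $X:=\{a_0,\dots,a_d\}$. Let $H$ be as in Proposition \ref{H}. Define $\mu$ to be the Beltrami coefficient of $H\circ\phi^{-1}$ on $\Ch\setminus K$, and $0$ on $K$.

We first check the hypothesis of Theorem \ref{david}. Since $a_j$ is repelling, the part $y\le d^{-k}$ of the ray $\phi((0,1)e_j)$ lies exponentially close to $a_j$. Let $z\in S_j$ have height $y\le1/d$, and let $z'$ be the point of the same height on the central radius of $S_j$. Koebe's theorem gives $|\phi(z)-\phi(z')|\le C\dist(\phi(z'),K)$. Hence there are $C$ and $\theta<1$ with
\begin{equation}\label{sector}
\phi\big(S_j\cap\{y\le d^{-k}\}\big)\subset D(a_j,C\theta^k)\qquad\text{for } k\ge1.
\end{equation}
By Proposition \ref{H}(3), almost every point at which the dilatation of $\mu$ exceeds $C(k+1)$ has a $p$-orbit which meets one of the discs in \eqref{sector}. By Theorem \ref{thmC}, the area of the set of such points decays exponentially in $k$. So Theorem \ref{david} provides a homeomorphism $\psi$.

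Put $\psi_p:=\psi$ and $\psi_\Lambda:=\psi\circ\phi\circ H^{-1}$. By the last part of Theorem \ref{david}, these maps are conformal on $\intr K$ and on $\D$, respectively. Define
\[ F:=\begin{cases} p&\text{on } K,\\ \phi\circ H^{-1}\circ\rho\circ H\circ\phi^{-1}&\text{on } \phi(H^{-1}(\D\setminus\intr\Pi)),\end{cases}\qquad\qquad \sigma:=\psi\circ F\circ\psi^{-1}. \]
Conditions (2) and (3) of Definition \ref{mating} hold by construction, and it remains to verify (1).

The ends of $\Pi$ lie in the horodiscs $H(S_j)$. So \eqref{sector} gives $\overline{\psi_\Lambda(\Pi)}=\psi_\Lambda(\Pi)\cup\psi(X)$, and the domain of $\sigma$ is $\overline\Omega$. By \eqref{sector} again, the set $V:=(K\setminus X)\cup\phi(A)$ is open. We have
\[ \Omega=\psi(V)\cup\psi_\Lambda(\D\setminus\Pi), \]
and $\sigma$ is meromorphic on the second set.

By Proposition \ref{H}(2), we have $F=p$ and $p^*\mu=\mu$ on $V$. Thus, near each noncritical point of $V$, the map $\psi\circ p$ is a $W^{1,1}_{\mathrm{loc}}$ embedding with Beltrami coefficient $\mu$. By Theorem \ref{david}, $\sigma$ is meromorphic on $\psi(V)$ away from finitely many points. These points are removable, by continuity.

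Finally, $F$ is continuous off $X$, and we check continuity at $a\in X$. On $K\cup\phi(A)$ we have $F=p$. Any other point near $a$ lies in $\phi(S_j)$ for some $j$ with $a_j=a$. If $w\to a$ within $\phi(S_j)$, then $\phi^{-1}(w)\to e_j$. By Proposition \ref{H}(1), the point $\phi^{-1}(F(w))$ then tends to $e_{-j}$ within $S_{-j}$. By \eqref{sector}, $F(w)\to a_{-j}=p(a)$.
\end{proof}

\section{The Quadratic Family}\label{sec_quad}

\begin{thm}[Dudko--Lyubich {\cite[Theorem 1.2]{DL}}]\label{hedgehog}
Let $p$ be a quadratic polynomial with an irrationally indifferent fixed point. Then there is a compact set $\mathcal H\subset\C$ containing the critical point such that $p:\mathcal H\to\mathcal H$ is a homeomorphism.
\end{thm}

\begin{prop}\label{neutral}
If $p_c$ has an irrationally indifferent cycle, then $\omega(0)$ contains no repelling periodic point.
\end{prop}

\begin{proof}
Suppose first that the indifferent cycle is a fixed point, and that $\mathcal O\subset\omega(0)\subset\mathcal H$ is a repelling cycle. By injectivity, the compact set $\mathcal H$ misses $p_c^{-1}(\mathcal O)\setminus\mathcal O$. Choose a neighborhood $V\not\ni0$ of $\mathcal O$ which is invariant under the inverse branches along $\mathcal O$, and so small that the rest of $p_c^{-1}(V)$ misses $\mathcal H$. Then $p_c^{-1}(V)\cap\mathcal H\subset V$. So the orbit of $0$ never enters $V$, which is a contradiction.

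If the cycle has period $n>1$, then $c$ lies on the boundary of a hyperbolic component of period $n$, at an irrational internal angle. By the tuning theorem \cite{DH,H2}, $p_c^n$ has a quadratic-like restriction about $0$ which is hybrid equivalent to a quadratic polynomial with an irrationally indifferent fixed point. A repelling cycle in $\omega(0)$ would meet the $\omega$-limit set of $0$ under $p_c^n$, and straightening would contradict the first case.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
\emph{Existence.} The rays of angles $0,1/3,2/3$ are fixed by $p_c^2$. So each marked point is either repelling or a multiple root of
\[ p_c^2(z)-z=(z^2-z+c)(z^2+z+c+1). \]
Multiple roots occur only for $c=1/4$ and $c=-3/4$. These two polynomials are geometrically finite, and Theorem \ref{LLM} applies to them. For every other $c\in\mathcal M$, Theorem \ref{thmB} applies, in view of Proposition \ref{neutral}.

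\emph{Symmetry.} Let $c$ be real, and put $T:=\psi_\Gamma(\intr\Pi)=\Ch\setminus\overline\Omega$. We show that the mating can be chosen with $\infty\in T$ and
\begin{equation}\label{sym}
\psi_\Gamma(\bar z)=\overline{\psi_\Gamma(z)}.
\end{equation}
If $c\ne1/4,-3/4$, choose $H$ symmetric, and normalize $\psi$ to fix $0$, $1$ and $\infty$. Then $\mu$ is symmetric, so $\psi$ is symmetric by the last part of Theorem \ref{david}. This gives \eqref{sym}.

For the two remaining parameters, $z\mapsto\overline{\sigma(\bar z)}$ is also a mating of $p_c$ with $\Gamma$. By the uniqueness in Theorem \ref{LLM}, some anti-M\"obius map $\iota$ conjugates $\sigma$ to itself. It permutes the components of the sets $\sigma^{-n}(T)$. Hence it preserves $\psi_p(\J(p_c))$, which is the set where this family of components fails to be locally finite, and so it preserves $\psi_\Gamma(\D)$. The anticonformal automorphism $\psi_\Gamma^{-1}\circ\iota\circ\psi_\Gamma$ of $\D$ preserves $\Pi$ and commutes with $\rho$. It therefore fixes $v_0$, the only vertex fixed by $\rho$, and must be complex conjugation. Thus $\iota$ fixes an arc pointwise, and is the reflection in a circle through $\psi_\Gamma(0)$. A M\"obius map sending this circle to $\hat{\mathbb R}$ and $\psi_\Gamma(0)$ to $\infty$ gives \eqref{sym}.

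By \eqref{sym} and Remark \ref{regular}, $\sigma(z)=\bar z$ on $\partial\Omega$. So $\sigma$ is the Schwarz function of $\Omega$.

\emph{The shape of $\Omega$.} If $c\in(-3/4,1/4]$, then $\J(p_c)$ is a Jordan curve. The three marked points are then distinct, and $\Omega$ is a Jordan domain.

If $c\in[-2,-3/4]$, the rays of angles $1/3$ and $2/3$ land at the $\alpha$-fixed point, so $a_1=a_2\ne a_0$. Hence $\Omega$ consists of two Jordan domains touching at $\psi_p(a_1)$. The first, $\Omega_1$, is bounded by $\overline{\psi_\Gamma(s_1)}$, and the second, $\Omega_2$, by $\overline{\psi_\Gamma(s_0\cup s_2)}$. As in \cite{AS}, a Riemann map $f_i:\D\to\Omega_i$ extends to a rational map by the formula $f_i(1/\bar z):=\overline{\sigma(f_i(z))}$. So a generic point of $T$ has $\deg f_i$ preimages under $\sigma$ in $\Omega_i$. But such a point has exactly one preimage in each $\psi_\Gamma(\D_j)$, and no others. Therefore $\deg f_1=1$ and $\deg f_2=2$. In particular, $\Omega_1$ is a round disc.

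Let $b:=\psi_p(a_0)\in\partial\Omega_2$, and suppose that the point of $\T$ corresponding to $b$ is not critical for $f_2$. Then near $b$ the map $\bar\sigma$ is the reflection in a regular analytic arc, so $\sigma$ sends the points of $\Omega_2$ near $b$ into $T$. This makes $b$ isolated in $\psi_p(K(p_c))$, which is false. So $f_2$ has a critical point on $\T$. Its other critical point lies outside $\overline\D$, since $f_2$ is injective on $\overline\D$. After precomposition with an automorphism of $\D$ and postcomposition with a M\"obius map, $f_2$ therefore becomes $z+z^2/2$. This map sends $\D$ onto a cardioid.
\end{proof}

\section{Remarks}\label{sec_rem}

The proof of Theorem \ref{thmB} uses the group only through Proposition \ref{H}, and so it applies to two other classes of maps treated in \cite{LLM}.

First, suppose that $n$ divides $d+1$, and that the rotation $R$ by $2\pi/n$ preserves $\Pi$ and satisfies $\rho\circ R=R^{-1}\circ\rho$. Then $\rho$ descends under $z\mapsto z^n$. The quotients are the factor Bowen--Series maps of \cite{MM2}, and the case $n=d+1$ corresponds to the Hecke groups. Since $m\circ R=R^{-1}\circ m$, the choices in generations $0$ and $1$ can be made so that $H$ commutes with $R$. Then $H$ descends too, and Theorem \ref{thmB} holds for the quotient map, with marked angles $jn/(d+1)$.

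Second, let $\gamma_j$ be the reflection in $s_j$, and put $m(z)=\bar z^d$ and $j^*=j$. Proposition \ref{H} holds with the same proof, with $S_j$ in place of $S_{-j}$. For an anti-polynomial $p$, one applies Theorem \ref{thmC} to $p^2$, and the last part of Theorem \ref{david} to $\overline{\psi\circ p}$. This gives Theorem \ref{thmB} for ideal polygon reflection groups, the mating being a Schwarz reflection.

We have not proved that the new matings are unique, or that they depend continuously on $c\in\mathcal M$. In degree $d\ge3$, two cases of the existence problem also remain. One is that of a parabolic marked point for a polynomial which is not geometrically finite. The other is that of a polynomial which has both an irrationally indifferent cycle and a recurrent critical orbit accumulating on a marked point. When the marked points are repelling, the second case would follow if Theorem \ref{thmC} held without hypotheses (i) and (ii). We do not know whether it does.

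\end{document}
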